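\documentclass{amsart}
\usepackage{amssymb,mathtools,enumerate,tikz-cd}
\usepackage[colorlinks]{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{chunk}[theorem]{}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{theorem}

\newcommand{\vf}{\varphi}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sL}{\mathsf L}
\newcommand{\sD}{\mathsf D}
\newcommand{\lotimes}{\otimes^{\mathrm L}}
\DeclareMathOperator{\hh}{H}
\DeclareMathOperator{\aq}{D}
\DeclareMathOperator{\ps}{P}
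\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\len}{length}

\title[Herzog's conjecture in every characteristic]{Derived fibers and Herzog's conjecture on the cotangent complex in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Herzog's conjecture that a local ring whose cotangent complex has bounded homology is a complete intersection. There is no restriction on the characteristic. The main work lies in positive and mixed characteristic, where the ranks of the cotangent complex are no longer given by the deviations. More generally, if a local homomorphism of finite flat dimension is not complete intersection, then its Andr\'e--Quillen homology and cohomology, with coefficients in any nonzero finitely generated module, are nonzero in infinitely many degrees. For coefficients of finite length the growth is exponential, at a rate that does not depend on the module. The proof takes place on the derived fiber and its iterated bar constructions. We show that the classes which these constructions fail to account for can be lifted from the fiber, and that they then force homology to appear with all coefficients.
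\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The cotangent complex linearizes the deformation theory of a ring, and its size is a measure of how singular the ring is. For a complete intersection it has projective dimension at most one, while a long line of work in local algebra shows that in all other cases it is infinite in one sense or another. This paper deals with the most direct of these senses: the number of degrees in which it has homology.

Let $\vf\colon Q\to R$ be a local homomorphism of commutative noetherian local rings, let $k$ be the residue field of $R$, and let $L_\vf$ be the cotangent complex. The Andr\'e--Quillen homology and cohomology of $\vf$ with coefficients in an $R$-module $M$ are
\[
\aq_n(\vf;M)=\hh_n(L_\vf\lotimes_RM)\quad\text{and}\quad \aq^n(\vf;M)=\Ext^n_R(L_\vf,M)\,.
\]
In his Recife lectures of 1980, Herzog conjectured that if $Q$ is regular, $\vf$ is surjective, and $\aq_n(\vf;R)=0$ for $n\gg0$, then $R$ is a complete intersection \cite{Her81}. We prove the conjecture in every characteristic, in the following stronger form.

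\begin{introthm}\label{intro:herzog}
Let $\vf\colon Q\to R$ be a local homomorphism of finite flat dimension that is not complete intersection, and let $M$ be a nonzero finitely generated $R$-module.
\begin{enumerate}[\rm(1)]
\item There are infinitely many $n$ with $\aq_n(\vf;M)\neq0$, and infinitely many $n$ with $\aq^n(\vf;M)\neq0$.
\item If $M$ has finite length, then
\[
\limsup_{n\to\infty}\big(\len\aq_n(\vf;M)\big)^{1/n}=\limsup_{n\to\infty}\big(\rank_k\aq_n(\vf;k)\big)^{1/n}>1\,.
\]
\end{enumerate}
\end{introthm}

Part (1) is Theorem~\ref{t:vanishing} and part (2) is a case of Theorem~\ref{t:growth}; both are proved for the larger class of maps of finite weak category. It follows, for instance, that a scheme of finite type over a field or over $\mathbb Z$ is a local complete intersection as soon as its cotangent complex is cohomologically bounded (Corollary~\ref{c:schemes}). There is a similar criterion for algebra retracts (Corollary~\ref{c:retracts}).

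For $M=k$, part (1) is Avramov's solution of a conjecture of Quillen \cite{Avr99}, and we make use of results from that paper. Briggs and Iyengar later showed that the vanishing of a single functor $\aq_n(\vf;-)$ with $n\geqslant1$ suffices \cite{BI23}, and Sch\"urg has recently proved Quillen's companion conjecture, for maps of arbitrary flat dimension, in positive characteristic \cite{Sch26}. These theorems concern the flat dimension of $L_\vf$. They allow $L_\vf$ to be, from some degree on, an infinite free resolution of a module, and this is the possibility that Herzog's conjecture excludes. Herzog confirmed it for rings of characteristic zero over which all finitely generated modules have rational Poincar\'e series, and Ulrich studied the vanishing of $\aq_n(\vf;R)$ in the linkage class of a complete intersection \cite{Ulr87}. For recent accounts see \cite{Fic25} and the appendix to \cite{Her81}.

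\begin{center}$*$\end{center}

Our approach has a parallel in the work of Briggs, Cameron, Letz and Pollitz on Koszul homomorphisms \cite{BCLP25}. They regard a finite map $\vf$ as a deformation of its derived fiber $F=k\lotimes_QR$, determine the size of the bar construction of $F$, and lift the result along the deformation to obtain information on complexes over $R$. When $\vf$ is Koszul and has finite projective dimension, the Poincar\'e series $\ps^F_k(t)$, which records the homology of this bar construction, is the reciprocal of an explicit polynomial. We also compute on the fiber and then lift, using iterated bar constructions. We need only that $\ps^F_k(t)$ grows no faster than a pole of finite order at its radius of convergence $\rho$. This holds without any formality assumption (Proposition~\ref{p:pole}).

Suppose that $\vf$ is surjective, and set $\aq^\vf_M(t)=\sum_n\len\aq_n(\vf;M)\,t^n$ for $M$ of finite length. If $k$ has characteristic zero then the coefficients of $\aq_k^\vf(t)$ are the deviations of $\vf$, so this series is comparable with $\log\ps^F_k(t)$ and has at worst a logarithmic singularity at $\rho$. By a recent theorem of Lyle \cite{Lyl26}, the Poincar\'e series of a module cannot be so small at its radius of convergence. In Section~\ref{s:minimal} we adapt his proof to allow for coefficients. The plan of confronting the deviations with the Betti numbers of a module is already present in Herzog's lectures.

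In positive and mixed characteristic this plan breaks down at its first step. The ranks of $L_\vf$ agree with the deviations in low degrees, but not in general \cite{And77}; Andr\'e--Quillen cohomology now carries operations of Steenrod type \cite{Goe90}, and the number of their composites itself grows exponentially. Our main technical result says that any excess of this kind is visible with \emph{all} coefficients. We write $\kappa(t)=\prod_{c\geqslant1}(1-t^c)^{-2}$.

\begin{introthm}\label{intro:comparison}
Let $\vf\colon Q\to R$ be a surjective local homomorphism with derived fiber $F$, let $e$ be the embedding dimension of $R$, and let $M$ be a nonzero $R$-module of finite length. For each real number $0<t<1$ one has, in $[0,\infty]$,
\[
\frac{1-t}{t\,\kappa(t)}\,\log\ps^F_k(t)\ \leqslant\ \aq^\vf_k(t)\ \leqslant\ \frac{(1+\kappa(t))^e}{t(1-t)}\,\log\ps^F_k(t)+(1+t^{-1})^e\,\aq^\vf_M(t)\,.
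\]
\end{introthm}

This is contained in Theorem~\ref{t:comparison}. To prove it we spread $F$ out over the Koszul complex $K$ of $R$, viewed as the derived fiber of a Cohen presentation. In this guise $K$ is a simplicial $k$-algebra even when $R$ contains no field. Starting from a high iterate of the bar construction of $F$ we build a tower of $k$-algebras, and each step of the tower removes the obstruction to crossing one Postnikov stage of $K$. After $e$ steps, the classes that have died are counted by the first term on the right, and those that survive give rise to homology with coefficients in $M$.

We finish in Section~\ref{s:examples} with Koszul homomorphisms, for which the bounds on the rate of growth can be written down.

\section{The bar construction of the derived fiber}\label{s:fiber}

In this section we estimate the Poincar\'e series of the derived fiber. Only differential graded (dg) algebras are needed here, and for these we refer to \cite{Avr98}. Until the end of Section~\ref{s:transfer}, the map $\vf\colon Q\to R$ is a surjective local homomorphism and $k$ is the common residue field.

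\begin{chunk}
We write $\preccurlyeq$ for coefficientwise inequality. A series with non-negative coefficients is evaluated at a real number $t>0$ in $[0,\infty]$, and $\leqslant$ compares such values. For a complex $Z$ whose homology modules have finite length and vanish in low degrees we set $\hh_Z(t)=\sum_n\len\hh_n(Z)\,t^n$. If $C$ is a non-negatively graded complex of finite rank free $R$-modules, then filtering $C$ by its brutal truncations gives
\begin{equation}\label{e:tensor}
\hh_{C\otimes_RZ}(t)\preccurlyeq\Big(\sum_i\rank_R(C_i)\,t^i\Big)\hh_Z(t)\,.
\end{equation}
We also make repeated use of the inequalities
\begin{equation}\label{e:log}
u(1-u)\leqslant\log(1+u)\leqslant-\log(1-u)\leqslant \frac u{1-u}\quad\text{for }0<u<1\,.
\end{equation}
\end{chunk}

\begin{chunk}\label{c:model}
Let $Q[Y]\to R$ be a minimal model of $\vf$. This is a dg algebra resolution obtained by adjoining a finite set $Y_n$ of variables in each degree $n\geqslant1$, exterior for odd $n$ and polynomial for even $n$, such that $\partial(Y)\subseteq\fm_QQ[Y]+(Y)^2$. The dg algebra $k[Y]=k\otimes_QQ[Y]$ represents the \emph{derived fiber} $F=k\lotimes_QR$. The cardinality $y_n$ of $Y_n$ is the deviation $\varepsilon_{n+1}(\vf)$, and we set $y(t)=\sum_ny_nt^n$.

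The homology of the bar construction of $F$ is $\Tor^F(k,k)$. Its Hilbert series is
\[
\ps^F_k(t)=\prod_{n\text{ even}}(1+t^{n+1})^{y_n}\prod_{n\text{ odd}}(1-t^{n+1})^{-y_n}\,;
\]
see \cite{Avr84} and \cite[Section~7.2]{Avr98}. From \eqref{e:log} we obtain
\begin{equation}\label{e:deviations}
t(1-t)\,y(t)\leqslant\log\ps^F_k(t)\leqslant\frac{t}{1-t}\,y(t)\quad\text{for }0<t<1\,.
\end{equation}
Filtering the bar construction by word length gives $\ps^F_k(t)\preccurlyeq(1-t(\ps^Q_R(t)-1))^{-1}$, where $\ps^Q_R(t)$ is the Poincar\'e series of $R$ over $Q$. Betti numbers grow at most exponentially, so $\ps^F_k(t)$ has positive radius of convergence.
\end{chunk}

\begin{chunk}\label{c:wcat}
Set $k[Y_{\geqslant n}]=k[Y]/(Y_{<n})$. The map $\vf$ has \emph{finite weak category} if there is an integer $s\geqslant2$ such that, for every $n\geqslant2$, all products of $s$ classes of positive degree in $\hh(k[Y_{\geqslant n}])$ vanish. We use the following results from \cite[Section~3]{Avr99} and \cite[Section~5]{AI03}.
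\begin{enumerate}[(a)]
\item If $\vf$ has finite flat dimension, then it has finite weak category.
\item If $\vf$ has finite weak category and is not complete intersection, that is, $\ker\vf$ is not generated by a regular sequence, then $\limsup_ny_n^{1/n}>1$.
\end{enumerate}
\end{chunk}

\begin{remark}\label{r:koszul}
Assume that $\vf$ is Koszul in the sense of \cite{BCLP25}: the dg algebra $F$ is formal, and $T=\Tor^Q(R,k)$ is a Koszul algebra for some weight grading $T=\bigoplus_wT_{(w)}$. The computation in \cite[Section~2]{BCLP25} then gives
\[
\ps^F_k(t)=\Big(\sum_{i,w}(-1)^w\rank_k(T_{i,(w)})\,t^{i+w}\Big)^{-1}.
\]
If $R$ has finite projective dimension over $Q$ this is a rational function, and its singularities are poles. The next result retains that much of the formula in general.
\end{remark}

\begin{proposition}\label{p:pole}
Assume that $\vf$ has finite weak category and is not complete intersection. The radius of convergence $\rho$ of $\ps^F_k(t)$ satisfies $0<\rho<1$, and
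\[
\log\ps^F_k(t)=O\Big(\log\frac1{\rho-t}\Big)\quad\text{as }t\nearrow\rho\,.
\]
\end{proposition}

By \ref{c:model} and \ref{c:wcat}(b) we have $0<\rho<1$, and $\rho$ is also the radius of convergence of $y(t)$. For the estimate we need a lemma. Its proof is a weighted form of the counting argument of F\'elix, Halperin and Thomas \cite{FHT82}, which also underlies \ref{c:wcat}(b).

\begin{lemma}\label{l:window}
In the setting of Proposition~\ref{p:pole}, the numbers $w_n=\sum_{j=n}^{2n}y_j\rho^j$, for $n\geqslant2$, are bounded.
\end{lemma}

\begin{proof}
For a graded $k$-space $U$ put $\|U\|=\sum_j\rank_k(U_j)\rho^j$. Let $s$ be as in \ref{c:wcat}. Fix $n\geqslant2$, write $w=w_n$, and suppose that $w\geqslant2s$.

Let $S$ be the subalgebra of $k[Y_{\geqslant n}]$ generated by $Y_n,\dots,Y_{2n}$, and let $S^l$ be the span of its monomials of length $l$. The generators of $S$ are cycles, because decomposable elements of $k[Y_{\geqslant n}]$ have degree at least $2n$. Hence $S^s$ consists of boundaries, and by the Leibniz rule it lies in the ideal generated by $\partial(Y_{>2n})$. Let $\pi\colon k[Y_{\geqslant n}]\to S$ be the retraction of graded algebras sending $Y_{>2n}$ to zero, and let $U\subseteq S^{\geqslant2}$ be the span of $\pi\partial(Y_{>2n})$. Applying $\pi$ we find that $S^s\subseteq U\cdot S$.

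Write $U=\bigoplus_{l\geqslant2}U^l$, where $U^l$ is a graded complement of $U\cap S^{>l}$ in $U\cap S^{\geqslant l}$. As $U^l$ embeds in $S^l$, it is concentrated in degrees $ln,\dots,2ln$. Moreover $\rank_kU_j\leqslant y_{j+1}$ for all $j$, and therefore $\|U^l\|\leqslant\rho^{-1}w_{ln+1}$. Modulo $S^{>s}$, the space $S^s$ is contained in the sum of the spaces $U^l\cdot S^j$ with $l+j\leqslant s$. Since $\|S^j\|\leqslant w^j$, this gives
\[
\|S^s\|\leqslant s\rho^{-1}\sum_{l=2}^sw_{ln+1}\,w^{s-l}\,.
\]
Each variable contributes at most $1$ to $w$, so counting squarefree monomials yields
\[
s!\,\|S^s\|\geqslant w(w-1)\cdots(w-s+1)\geqslant(w/2)^s\,.
\]
Set $\delta=\rho/(2^ss!\,s^2)$. The two estimates show that $w_{ln+1}\geqslant\delta w^l$ for some $2\leqslant l\leqslant s$, and so $\delta w_{ln+1}\geqslant(\delta w_n)^l$.

Now suppose that $\delta w_n\geqslant2$ for some $n\geqslant 2$; this implies $w_n\geqslant2s$. Iterating the last inequality, we obtain integers $n_0=n$ and $n_{i+1}=l_in_i+1$ with $l_i\geqslant2$ and $\delta w_{n_i}\geqslant2^{l_0\cdots l_{i-1}}$. Since $n_{i+1}+1\leqslant l_i(n_i+1)$, it follows that $w_{n_i}\geqslant2^{n_i/(n+1)}$ for all $i$. This is impossible, as $\limsup_j(y_j\rho^j)^{1/j}=1$. Thus $w_n<2/\delta$ for all $n\geqslant2$.
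\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:pole}]
Let $C$ be a bound for the $w_n$ and put $x=t/\rho<1$. Grouping the terms of $y(t)$ along the intervals $[2^i,2^{i+1}]$ gives
\[
y(t)\leqslant y_1+C\sum_{i\geqslant1}x^{2^i}\leqslant y_1+2C\sum_{j\geqslant1}\frac{x^j}{j}=y_1-2C\log(1-x)\,.
\]
It remains to apply \eqref{e:deviations}.
\end{proof}

\section{Background on simplicial algebras}\label{s:simplicial}

Outside of characteristic zero the cotangent complex cannot be computed from the minimal model, so in this section and the next we work with simplicial commutative rings, up to weak equivalence. In these two sections all tensor products, symmetric algebras, pushouts and pullbacks are derived. General references are \cite{Qui67,Qui70,TV08}.

We write $\hh_n(A)$ for the $n$th homotopy group of a simplicial ring $A$, and $\sD(A)$ for the derived category of $A$-modules. A module $N$ is \emph{$c$-connective} if $\hh_j(N)=0$ for $j<c$, and $\tau_{\leqslant m}$ denotes Postnikov truncation.

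\begin{chunk}\label{c:augmented}
Let $K$ be a simplicial ring and $G$ an augmented $K$-algebra, with augmentation ideal $\bar G$. The \emph{bar construction} and the \emph{cotangent fiber} of $G$ are
\[
\sB G=K\otimes_GK\quad\text{and}\quad \sL G=K\otimes_GL_{G/K}\,.
\]
The first is again an augmented $K$-algebra, and the second is a $K$-module. Both commute with base change in $K$. The functor $\sL$ preserves pushouts, and hence $\sL\sB G\simeq\Sigma\sL G$. For a connective $K$-module $N$ one has $\sL\Sym(N)\simeq N$ and $\sB\Sym(N)\simeq\Sym(\Sigma N)$. The augmentation ideal of $\sB G$ is $\Sigma(K\otimes_G\bar G)$, which is $(c+1)$-connective if $\bar G$ is $c$-connective.
\end{chunk}

\begin{chunk}\label{c:field}
For $c\geqslant1$ let $\cA_c$ be the class of augmented simplicial $k$-algebras $A$ such that $\bar A$ is $c$-connective and each $\hh_j(A)$ has finite rank. For a map $T\to A$ in $\cA_1$ there is a spectral sequence
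\begin{equation}\label{e:ss}
\Tor^{\hh(T)}(k,\hh(A))\Longrightarrow\hh(k\otimes_TA)\,;
\end{equation}
see \cite[II.6]{Qui67}. Bounding its starting page by the bar complex gives
\begin{equation}\label{e:bar}
\hh_{k\otimes_TA}(t)\preccurlyeq\frac{\hh_A(t)}{1-t\hh_{\bar T}(t)}\,.
\end{equation}
In particular $\sB$ maps $\cA_c$ to $\cA_{c+1}$.

Quillen's fundamental spectral sequence \cite[Section~6]{Qui70} arises from the powers of the augmentation ideal in a free model of $A$. For $A$ in $\cA_1$ it converges from $\hh(\Sym(\sL A))$ to $\hh(A)$, so that
\begin{equation}\label{e:quillen}
\hh_A(t)\preccurlyeq\hh_{\Sym(\sL A)}(t)\,.
\end{equation}

Finally, $\tau_{\leqslant m}A$ is obtained from $A$ by attaching cells of dimension at least $m+2$. Hence $\hh_j(\sL A)\to\hh_j(\sL\tau_{\leqslant m}A)$ is bijective for $j\leqslant m$.
\end{chunk}

\begin{chunk}\label{c:simplicial-fiber}
From now on we regard the derived fiber $F=k\otimes_QR$ as a simplicial $k$-algebra. It lies in $\cA_1$, and base change gives $\sL F\simeq k\otimes_RL_\vf$. The normalized chains on $F$ form a dg algebra quasi-isomorphic to $k[Y]$, and so the Eilenberg--Zilber theorem gives $\hh_{\sB F}(t)=\ps^F_k(t)$; cf.\ \cite[Section~2]{Avr99}.
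\end{chunk}

\begin{chunk}\label{c:square-zero}
A map $S'\to S$ of $K$-algebras is a \emph{square-zero extension} by an $S$-module $N$ if $S'$ is the pullback of a $K$-linear derivation $S\to S\oplus\Sigma N$ against the zero derivation. Given a map of $K$-algebras $g\colon G\to S$, restricting the derivation along $g$ defines a class in $\Hom_{\sD(G)}(L_{G/K},\Sigma N)$. This class vanishes if and only if $g$ lifts to $S'$ up to homotopy.

For $i\geqslant1$ the map $\tau_{\leqslant i}K\to\tau_{\leqslant i-1}K$ is a square-zero extension by $\Sigma^i\hh_i(K)$; see \cite[Lemma~2.2.1.1]{TV08}. The derivation in question is the projection of the relative cotangent complex of this map onto its homology in degree $i+1$, and is therefore $K$-linear.
\end{chunk}

The next lemma says that the size of iterated bar constructions is controlled uniformly in the number of iterations. Estimates of Poincar\'e series of simplicial algebras were applied to Andr\'e--Quillen homology by Turner \cite{Tur00}. For $A$ in $\cA_1$ we write $q_A(t)$ for the Hilbert series of the space of indecomposables of the algebra $\hh(A)$. Recall that $\kappa(t)=\prod_{c\geqslant1}(1-t^c)^{-2}$; this is finite and continuous for $0<t<1$.

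\begin{lemma}\label{l:iterated}
Let $0<t<1$, and let $A$ be an algebra in $\cA_c$ that is the bar construction of an augmented $k$-algebra.
\begin{enumerate}[\rm(1)]
\item One has $(1-t^c)\,q_A(t)\leqslant\log\hh_A(t)\leqslant(1-t^c)^{-1}q_A(t)$.
\item For all $r\geqslant0$ one has $q_{\sB^rA}(t)\leqslant\kappa(t)\,t^r\,q_A(t)$.
\item If $N$ is a $c$-connective complex of $k$-spaces and each $\hh_j(N)$ has finite rank, then $\Sym(N)$ is a bar construction, it lies in $\cA_c$, and $q_{\Sym(N)}(t)\leqslant\kappa(t)\hh_N(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extending scalars changes none of the series, so we may assume that $k$ is perfect. Since $A$ is a bar construction, $\hh(A)$ is a connected graded-commutative Hopf algebra. By the Hopf--Borel theorem \cite[Section~7]{MM65} it is a tensor product of algebras of the form $k[x]$ or $k[x]/(x^h)$ with $h\geqslant2$. Consider one such factor, with $x$ of degree $d\geqslant c$. It contributes $t^d$ to $q_A(t)$, and its Hilbert series lies between $1+t^d$ and $(1-t^d)^{-1}$. Thus (1) follows from \eqref{e:log}.

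Over this factor, the Hilbert series of $\Tor(k,k)$ with respect to total degree is $1+t^{d+1}$ or $(1+t^{d+1})/(1-t^{hd+2})$. In both cases its value is at most $(1-t^{d+1})^{-1}$. So \eqref{e:ss} and \eqref{e:log} give $\log\hh_{\sB A}(t)\leqslant t(1-t^c)^{-1}q_A(t)$. Applying (1) to $\sB A$ we get
\[
q_{\sB A}(t)\leqslant t(1-t^c)^{-2}q_A(t)\,.
\]
As $\sB^jA$ lies in $\cA_{c+j}$, iterating this inequality proves (2).

For (3), note that $\Sym(N)\simeq\sB\Sym(\Sigma^{-1}N)$. The homology of $\Sym(\Sigma k)\simeq\sB(k[x])$ is an exterior algebra on one generator of degree $1$. By (2), for $d\geqslant 1$ the algebra $\Sym(\Sigma^dk)\simeq\sB^{d-1}\Sym(\Sigma k)$, which lies in $\cA_d$, satisfies $q(t)\leqslant\kappa(t)t^d$. Now $N$ is a direct sum of complexes $\Sigma^dk$, the functor $\Sym$ takes sums to tensor products, and $q$ is additive on tensor products.
\end{proof}

\section{Transfer from the derived fiber}\label{s:transfer}

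We now compare the cotangent complex of $\vf$ with the bar construction of its fiber. No finiteness assumption on the flat dimension is needed for this. We say that an $R$-complex $W$ has \emph{finite length} if the module $\bigoplus_i\hh_i(W)$ does, and in this case we set
\[
\aq^\vf_W(t)=\hh_{L_\vf\otimes_RW}(t)\,.
\]
The coefficients are finite because the homology modules of $L_\vf$ are finitely generated.

\begin{theorem}\label{t:comparison}
Let $e$ be the embedding dimension of $R$, and let $W$ be an $R$-complex of finite length whose homology is nonzero and concentrated in degrees $0,\dots,a$. For $0<t<1$ there are inequalities
\begin{align}
\log\ps^F_k(t)&\leqslant\frac{t\,\kappa(t)}{1-t}\,\aq^\vf_k(t)\,,\label{e:lower}\\
\aq^\vf_k(t)&\leqslant\frac{(1+\kappa(t))^e}{t(1-t)}\,\log\ps^F_k(t)+t^{-a}(1+t^{-1})^e\,\aq^\vf_W(t)\,.\label{e:upper}
\end{align}
\end{theorem}

The proof is given after two lemmas. It uses a resolution in the style of Adams, taken in the range of degrees where products play no role. The relation between this stable range and Andr\'e--Quillen homology has been studied by Schwede \cite{Sch01}; we prove what we need directly.

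\begin{construction}\label{c:plus}
Fix $c\geqslant1$ and put $m=2c-1$. For $A$ in $\cA_c$, the inclusion of the augmentation ideal induces a map of augmented algebras $\Sym(\bar A)\to A$. We define
\[
A^+=\tau_{\leqslant m}\big(k\otimes_{\Sym(\bar A)}A\big)\,.
\]
This comes with a map of augmented $k$-algebras $A\to A^+$.
\end{construction}

\begin{lemma}\label{l:plus}
The algebra $A^+$ lies in $\cA_c$ and has the following properties.
\begin{enumerate}[\rm(1)]
\item One has $\hh_{\overline{A^+}}(t)\leqslant(1+\kappa(t))\hh_{\bar A}(t)$ for $0<t<1$.
\item For $j\leqslant m$ the kernel of $\hh_j(\sL A)\to\hh_j(\sL A^+)$ has rank at most $\rank_k\hh_j(\bar A)$.
\item The map $\bar A\to\overline{A^+}$ is zero in $\sD(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $T=\Sym(\bar A)$. This is in $\cA_c$ by Lemma~\ref{l:iterated}(3), and so is $A^+$ by \eqref{e:bar}. In degrees $1,\dots,m$ the right-hand side of \eqref{e:bar} agrees with $\hh_{\bar A}(t)+t\hh_{\bar T}(t)$, and in these degrees $\hh(T)$ has no nonzero decomposable elements. Hence
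\[
\hh_{\overline{A^+}}(t)\preccurlyeq\hh_{\bar A}(t)+t\,q_T(t)\,,
\]
and (1) follows from Lemma~\ref{l:iterated}(3).

By \ref{c:augmented} there is an exact triangle $\bar A\to\sL A\to\sL(k\otimes_TA)$. Together with the last statement of \ref{c:field} this proves (2).

For (3), we first observe that $\bar A\to\overline{A^+}$ is zero in homology. Indeed, the map $\hh(\bar T)\to\hh(\bar A)$ is surjective, and $T\to A^+$ factors through $k$. Next, let $N$ be any $c$-connective $A$-module. The fiber $\bar A\otimes_AN$ of $N\to k\otimes_AN$ is $2c$-connective, so this map is bijective in homology in degrees at most $m$. Consider the commutative square
\[
\begin{tikzcd}
\bar A\ar[r]\ar[d] & \overline{A^+}\ar[d,"\simeq"]\\
\tau_{\leqslant m}(k\otimes_A\bar A)\ar[r] & \tau_{\leqslant m}(k\otimes_A\overline{A^+})
\end{tikzcd}
\]
in $\sD(A)$. Both vertical maps are bijective in homology in degrees at most $m$, so the right one is an isomorphism and the bottom map is zero in homology. The bottom map comes from $\sD(k)$ by restriction of scalars, and therefore it is zero. Hence so is the top map.
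\end{proof}

The next lemma is the lifting step. It is a nonlinear relative of the ghost lemma: an arbitrary deformation over $K$ maps to a constant one, once Construction~\ref{c:plus} has been applied as many times as $K$ has Postnikov stages.

\begin{lemma}\label{l:lifting}
Let $K$ be a simplicial $k$-algebra with $\hh_0(K)=k$ and $\hh_i(K)=0$ for $i>e$. Let $c\geqslant e+2$, and let $G$ be an augmented $K$-algebra such that $\bar G$ and $\sL G$ are $c$-connective. Suppose given a map of $k$-algebras $k\otimes_KG\to A_0$ with $A_0$ in $\cA_c$, and set $A_i=A_{i-1}^+$ for $i\geqslant1$. Then there is a map of $K$-modules
\[
\Theta\colon\sL G\longrightarrow\sL A_e\otimes_kK
\]
such that $k\otimes_K\Theta$ is the map $\sL(k\otimes_KG)\to\sL A_e$ induced by $k\otimes_KG\to A_0\to A_e$.
\end{lemma}

\begin{proof}
Set $K_i=\tau_{\leqslant i}K$ and $V_i=\hh_i(K)$, so that $K_0=k$ and $K_e=K$. By induction on $i\leqslant e$ we construct maps of $K$-algebras
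\[
g_i\colon G\longrightarrow A_i\otimes_kK_i
\]
whose composite with $A_i\otimes_kK_i\to A_i$ is the given map $G\to k\otimes_KG\to A_i$. This condition defines $g_0$.

Assume that $g_{i-1}$ has been constructed. For any $k$-algebra $A$, applying $A\otimes_k-$ to the pullback square in \ref{c:square-zero} exhibits $A\otimes_kK_i\to A\otimes_kK_{i-1}$ as a square-zero extension of $K$-algebras by $\Sigma^iA\otimes_kV_i$. This description is natural in $A$, and $A\otimes_kK_{i-1}$ acts on the kernel through $A$. The obstruction to lifting $g_{i-1}$ is thus a class
\[
o\in\Hom_{\sD(G)}\big(L_{G/K},\Sigma^{i+1}A_{i-1}\otimes_kV_i\big)\,.
\]
Since $i+1<c$ we have
\[
\Hom_{\sD(G)}(L_{G/K},\Sigma^{i+1}V_i)\cong\Hom_{\sD(k)}(k\otimes_K\sL G,\Sigma^{i+1}V_i)=0\,,
\]
and so $o$ factors through $\Sigma^{i+1}\bar A_{i-1}\otimes_kV_i$. By Lemma~\ref{l:plus}(3), the image of $o$ under $A_{i-1}\to A_i$ is zero. By naturality this image is the obstruction to lifting the composite
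\[
G\xrightarrow{\ g_{i-1}\ }A_{i-1}\otimes_kK_{i-1}\longrightarrow A_i\otimes_kK_{i-1}
\]
to $A_i\otimes_kK_i$. We let $g_i$ be any lift, and this completes the induction.

The map $\tau_{\leqslant e}K\to\tau_{\leqslant e}G$ is an equivalence, and $K=\tau_{\leqslant e}K$. Therefore there is only one map of $K$-algebras $G\to K$ up to homotopy. It follows that $g_e\colon G\to A_e\otimes_kK$ is compatible with the augmentations, and we take $\Theta=\sL g_e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:comparison}]
We abbreviate $\kappa(t)$ to $\kappa$ and set $b_n=\rank_k\aq_n(\vf;k)$. Since $\sL\sB F\simeq\Sigma\sL F$ has Hilbert series $t\aq^\vf_k(t)$, the inequality \eqref{e:lower} follows from \eqref{e:quillen} for $A=\sB F$, together with parts (1) and (3) of Lemma~\ref{l:iterated}.

To prove \eqref{e:upper}, choose a minimal Cohen presentation $P\to\widehat R$ and let $K=k\otimes_P\widehat R$ be its derived fiber. The simplicial ring $K$ is both a $k$-algebra and an $R$-algebra. As an $R$-complex it is quasi-isomorphic to the Koszul complex on a minimal generating set of $\fm_R$. In particular $\hh_0(K)=k$ and $\hh_i(K)=0$ for $i>e$.

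The $K$-algebra $K\otimes_QR$ is augmented by multiplication. Its augmentation ideal is $1$-connective, its base change to $k$ is $F$, and its cotangent fiber is $K\otimes_RL_\vf$, which is $1$-connective as $\vf$ is surjective. Fix $r>e$ and set
\[
G=\sB^r(K\otimes_QR)\,,\quad c=r+1\quad\text{and}\quad m=2r+1\,,
\]
where the bar constructions are formed over $K$. By \ref{c:augmented} we have $k\otimes_KG\simeq\sB^rF$ and $\sL G\simeq\Sigma^r(K\otimes_RL_\vf)$, and the hypotheses of Lemma~\ref{l:lifting} hold with $A_0=\tau_{\leqslant m}\sB^rF$. Let $A_i$ and $\Theta$ be as in that lemma. For $0\leqslant n\leqslant r+1$ consider the map
\[
\theta_n=\hh_{n+r}(k\otimes_K\Theta)\colon\aq_n(\vf;k)\longrightarrow\hh_{n+r}(\sL A_e)\,.
\]
We bound its kernel and its image separately.

\emph{The kernel.} The map $\theta_n$ is induced by $\sB^rF\to A_0\to\dots\to A_e$. Since $n+r\leqslant m$, Lemma~\ref{l:plus}(2) and the last statement of \ref{c:field} give
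\[
\rank_k\ker\theta_n\leqslant\sum_{i=0}^{e-1}\rank_k\hh_{n+r}(\bar A_i)\,.
\]
The algebra $\hh(\sB^rF)$ has no nonzero decomposable elements in degrees at most $m$. Hence Lemma~\ref{l:iterated} and \ref{c:simplicial-fiber} yield
\[
\hh_{\bar A_0}(t)\leqslant q_{\sB^rF}(t)\leqslant\kappa\,t^{r-1}q_{\sB F}(t)\leqslant\frac{\kappa\,t^{r-1}}{1-t}\log\ps^F_k(t)\,.
\]
Using Lemma~\ref{l:plus}(1) and $\kappa\sum_{i<e}(1+\kappa)^i\leqslant(1+\kappa)^e$, we conclude that
\begin{equation}\label{e:kernel}
\sum_{n=0}^{r+1}\rank_k(\ker\theta_n)\,t^n\leqslant t^{-r}\sum_{i=0}^{e-1}\hh_{\bar A_i}(t)\leqslant\frac{(1+\kappa)^e}{t(1-t)}\log\ps^F_k(t)\,.
\end{equation}

\emph{The image.} Let $u$ be the rank of $\theta_n$. The complex $\sL A_e$ is a direct sum of shifts of $k$. Composing $\Theta$ with a suitable projection and desuspending, we obtain a map of $K$-modules
\[
\psi\colon K\otimes_RL_\vf\longrightarrow\Sigma^nK^u
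\]
such that $\hh_n(k\otimes_K\psi)$ is surjective. The $K$-module $Z=K\otimes_RW$ has nonzero homology, by Nakayama's lemma. Let $d\leqslant a+e$ be its top degree. Since $\hh_d(Z)$ is a module over $\hh_0(K)=k$, there is a map $\iota\colon\Sigma^dk\to Z$ in $\sD(K)$ that is injective in homology. Tensoring $\psi$ with $\iota$ over $K$ gives a commutative square
\[
\begin{tikzcd}
L_\vf\otimes_R\Sigma^dk\ar[r]\ar[d] & \Sigma^{n+d}k^u\ar[d]\\
L_\vf\otimes_RZ\ar[r] & \Sigma^nZ^u\,.
\end{tikzcd}
\]
On $\hh_{n+d}$ the top map is surjective and the right map is injective. Therefore $u\leqslant\len\hh_{n+d}(L_\vf\otimes_RZ)$. Applying \eqref{e:tensor} to the Koszul complex, we get
\begin{equation}\label{e:image}
\sum_{n=0}^{r+1}\rank_k(\theta_n)\,t^n\leqslant t^{-d}\hh_{L_\vf\otimes_RZ}(t)\leqslant t^{-a-e}(1+t)^e\aq^\vf_W(t)\,.
\end{equation}

Adding \eqref{e:kernel} and \eqref{e:image} bounds $\sum_{n\leqslant r+1}b_nt^n$ by the right-hand side of \eqref{e:upper}. This bound does not depend on $r$, and we let $r$ tend to infinity.
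\end{proof}

\begin{remark}
If $k$ has characteristic zero then $\rank_k\aq_n(\vf;k)=y_n$ for all $n$, see \cite[Section~4]{Avr99}, and \eqref{e:deviations} can serve in place of Theorem~\ref{t:comparison} in what follows. In the proof above this is reflected by the fact that $\Sym(\bar A)\to A$ is then an equivalence in the relevant range, so that the tower collapses after one step. In characteristic $p$ the functors $\Sym^{p^i}$ contribute homology in this range, and this is why the lifting argument is needed.
\end{remark}

\section{Minimal complexes with small homology}\label{s:minimal}

Lyle proved that if a finitely generated module has infinite projective dimension and curvature $\lambda$, then its Betti numbers are bounded below by a positive multiple of $\lambda^n$ \cite[Theorem~B]{Lyl26}. In this section we need a version for complexes that are only nearly exact, and only after tensoring with given coefficients. The method, an iterated averaging of length functions along syzygies, is Lyle's. We add the coefficients and the error terms, and we construct the average using a device of Patterson \cite{Pat76}.

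Here $R$ is any local ring with residue field $k$, and unadorned tensor products are taken over $R$. Let $\mathcal F$ be the class of non-negatively graded complexes of finite rank free $R$-modules. Such a complex $X$ is \emph{minimal} if $\partial X\subseteq\fm_RX$.

\begin{proposition}\label{p:lyle}
Let $X$ be a minimal complex in $\mathcal F$, set $b_n=\rank_RX_n$, and assume that $b(t)=\sum_nb_nt^n$ has radius of convergence $\rho$, with $0<\rho<\infty$. Let $W$ be a complex of finite length with nonzero homology. If the radius of convergence of $\hh_{X\otimes W}(t)$ is larger than $\rho$, then
\[
\liminf_{t\nearrow\rho}\ (\rho-t)\,b(t)>0\,.
\]
\end{proposition}

Let $\mathcal S$ be the space of real sequences $(x_n)_{n\geqslant0}$ for which there are $C$ and $j$ with $|x_n|\leqslant C(b_n+\dots+b_{n+j})$ for all $n$.

\begin{lemma}\label{l:average}
There is a linear map $\Lambda\colon\mathcal S\to\mathbb R$, non-negative on non-negative sequences, such that
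\begin{enumerate}[\rm(1)]
\item $\Lambda(b_n)=1$, and $\Lambda(x_{n+1})=\rho^{-1}\Lambda(x_n)$ for all $(x_n)$ in $\mathcal S$;
\item $\Lambda(x_n)=0$ if $x_n=O(\tau^{-n})$ for some $\tau>\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first choose a non-decreasing positive sequence $(u_n)$ with $u_{n+1}/u_n\to1$ and $\sum_nu_nb_n\rho^n=\infty$. Start with $u_0=1$ and $N_0=0$. Given $N_{i-1}$, put $u_{n+1}=(1+1/i)u_n$ for $n\geqslant N_{i-1}$, until an index $N_i>N_{i-1}$ is reached with $u_{N_i}b_{N_i}\rho^{N_i}\geqslant1$. Such an index exists because $\limsup_n(b_n\rho^n)^{1/n}=1$.

For $(x_n)$ in $\mathcal S$ and $\rho/2\leqslant t<\rho$ consider the quotient
\[
\frac{\sum_nu_nx_nt^n}{\sum_nu_nb_nt^n}\,.
\]
It is bounded in $t$, since $\sum_nu_nb_{n+i}t^n\leqslant t^{-i}\sum_nu_nb_nt^n$. Fix a sequence of values of $t$ increasing to $\rho$, and let $\Lambda(x_n)$ be the limit of the quotient along a fixed non-principal ultrafilter. The denominator tends to infinity, so no finite set of terms affects the limit. Now (1) follows from $u_{n+1}/u_n\to1$, and (2) holds because in that case the numerator is bounded.
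\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:lyle}]
After a shift we may assume that $\hh_0(W)\neq0$ and that $\hh(W)$ is concentrated in degrees $0,\dots,a$. The coefficient of $t^n$ in $(1+t+\dots+t^a)b(t)$ is $b_{n-a}+\dots+b_n$. It therefore suffices to derive a contradiction from the assumption
\begin{equation}\label{e:assumption}
\liminf_{n\to\infty}\ \rho^n(b_{n-a}+\dots+b_n)=0\,.
\end{equation}

Set $S_n=\Sigma^{-n}X_{\geqslant n}$, and let $E$ be the minimal free resolution of $k$. For $C$ in $\mathcal F$ and $j\in\mathbb Z$ we define
\[
f^0_j(C)=\len\hh_j(C\otimes W)\quad\text{and}\quad f^{r+1}_j(C)=\Lambda\big(f^r_j(S_n\otimes C)\big)\,,
\]
where $\Lambda$ is applied in the variable $n$. Each $f=f^r$ is non-negative, is invariant under isomorphisms, and has the following properties.
\begin{enumerate}[(i)]
\item One has $f_j=0$ for $j<0$, and $f_j(\Sigma C)=f_{j-1}(C)$.
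\item One has $f_j(C\otimes C')\leqslant\sum_i\rank_R(C_i)f_{j-i}(C')$, with equality if $C$ is minimal and $C'=E$.
\item If $0\to C'\to C\to C''\to0$ is exact, then $f_j(C'')\leqslant f_j(C)+f_{j-1}(C')$.
\end{enumerate}
For $r=0$ these follow from \eqref{e:tensor}, the K\"unneth formula over $k$, and the long exact sequence in homology. If they hold for $f^r$, then (ii) shows that the sequence defining $f^{r+1}_j(C)$ lies in $\mathcal S$, and they pass to $f^{r+1}$ by linearity and positivity of $\Lambda$. For the equality in (ii) one uses that $S_n\otimes C$ is minimal.

Choose $\tau>\rho$ with $f^0_j(X)=O(\tau^{-j})$. We claim that for every $r\geqslant0$
\begin{equation}\label{e:claim}
f^r_j(R)=0\ \text{ for }j>a\,,\quad\text{and}\quad f^r_j(X)=O(\tau^{-j})\ \text{ as }j\to\infty\,.
\end{equation}
This is true for $r=0$. Assume it for $f=f^r$, and write $f'=f^{r+1}$. For $j>a$, the exact sequence $0\to X_{<n}\to X\to\Sigma^nS_n\to0$ gives
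\[
f_j(S_n)\leqslant f_{n+j}(X)+\sum_{i<n}b_if_{n+j-1-i}(R)=f_{n+j}(X)=O(\tau^{-n})\,.
\]
So $f'_j(R)=0$ by Lemma~\ref{l:average}(2). Next, tensoring the degreewise split sequence $0\to R^{b_n}\to S_n\to\Sigma S_{n+1}\to0$ with $X$ gives
\[
f_j(S_{n+1}\otimes X)\leqslant f_{j+1}(S_n\otimes X)+b_nf_j(X)\,.
\]
Applying $\Lambda$ we obtain $\rho^{-1}f'_j(X)\leqslant f'_{j+1}(X)+f_j(X)$. Hence for all $N>j$
\[
\rho^jf'_j(X)\leqslant\rho^Nf'_N(X)+\sum_{i\geqslant j}\rho^{i+1}f_i(X)\,.
\]
By (ii) we have $f'_N(X)\leqslant\sum_{i=0}^ab_{N-i}f'_i(R)$, so \eqref{e:assumption} implies $\liminf_N\rho^Nf'_N(X)=0$. The remaining sum is $O((\rho/\tau)^j)$. Thus $f'_j(X)=O(\tau^{-j})$, and \eqref{e:claim} is proved.

Finally, write $f^r(C)=\sum_jf^r_j(C)z^j$. Since $\Lambda(b_{n+i})=\rho^{-i}$, property (ii) gives
\[
f^r(R)\preccurlyeq\frac{f^0(R)}{(1-z/\rho)^r}\quad\text{and}\quad\frac{f^0(E)}{(1-z/\rho)^r}=f^r(E)\preccurlyeq\ps^R_k(z)\,f^r(R)\,.
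\]
By the first inequality and \eqref{e:claim}, $f^r(R)$ is a polynomial of degree at most $a$ whose coefficients are $O(r^a)$ as $r\to\infty$. Comparing the coefficients of $z^{a+1}$ in the second, we find
\[
\binom{r+a}{a+1}\rho^{-a-1}f^0_0(E)=O(r^a)\,.
\]
This is a contradiction, because $f^0_0(E)=\rank_k(k\otimes\hh_0(W))$ is positive.
\end{proof}

\section{Growth of cotangent homology}\label{s:main}

We can now assemble the proof of Theorem~\ref{intro:herzog}. In this section $\vf\colon Q\to R$ is an arbitrary local homomorphism and $k$ is the residue field of $R$.

\begin{chunk}\label{c:cohen}
By \cite{AFH94} the map $Q\to\widehat R$ has a Cohen factorization $Q\to Q'\xrightarrow{\vf'}\widehat R$: the first map is flat with regular closed fiber, $Q'$ is complete, and $\vf'$ is surjective. One says that $\vf$ is \emph{complete intersection}, or has \emph{finite weak category}, if this is true of $\vf'$. Neither notion depends on the factorization; see \cite[Sections~2 and~5]{AI03}.

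If $\vf$ has finite flat dimension then so does $\vf'$ \cite[Section~3]{AFH94}, and hence $\vf$ has finite weak category by \ref{c:wcat}(a). The weak category is also finite when $\vf$ is \emph{small}, meaning that the induced map on the Tor algebras of the residue fields is injective \cite[Sections~4 and~5]{AI03}.

For an $R$-complex $W$ of finite length there is a natural map
\[
L_\vf\lotimes_RW\longrightarrow L_{\vf'}\lotimes_{\widehat R}(\widehat R\otimes_RW)\,.
\]
For $W=k$ it is bijective in homology in degrees at least $2$ \cite[Section~1]{Avr99}, so its cone has bounded homology. Every $W$ is built from finitely many shifts of $k$, so in general the map is bijective in homology in all large degrees. In particular these homology modules have finite length, and we may define
\[
\gamma_\vf(W)=\limsup_{n\to\infty}\big(\len\hh_n(L_\vf\lotimes_RW)\big)^{1/n}\,.
\]
\end{chunk}

\begin{theorem}\label{t:growth}
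Let $\vf$ be a local homomorphism of finite weak category that is not complete intersection. Let $F$ be the derived fiber of $\vf'$, and let $\rho$ be the radius of convergence of $\ps^F_k(t)$. For every $R$-complex $W$ of finite length with nonzero homology,
\[
\gamma_\vf(W)=\gamma_\vf(k)\geqslant\rho^{-1}>1\,.
\]
\end{theorem}

\begin{proof}
By \ref{c:cohen} we may assume that $\vf$ is surjective, and after a shift that $\hh(W)$ lies in non-negative degrees. Let $X$ be a minimal free resolution of $L_\vf$, so that $\sum_n\rank_R(X_n)t^n=\aq^\vf_k(t)$. Write $\rho_k$ and $\rho_W$ for the radii of convergence of $\aq^\vf_k(t)$ and $\aq^\vf_W(t)$. We have $0<\rho<1$ by Proposition~\ref{p:pole}, while $\rho_k\leqslant\rho$ by \eqref{e:lower} and $\rho_k\leqslant\rho_W$ by \eqref{e:tensor}. It remains to rule out $\rho_k<\rho_W$.

Suppose that this inequality holds. By \eqref{e:upper}, the series $\aq^\vf_k(t)$ converges for $0<t<\min\{\rho,\rho_W\}$, and this forces $\rho_k=\rho$. Then $\aq^\vf_W(t)$ remains bounded as $t\nearrow\rho$, so \eqref{e:upper} and Proposition~\ref{p:pole} give
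\[
\aq^\vf_k(t)=O\Big(\log\frac1{\rho-t}\Big)\quad\text{as }t\nearrow\rho\,.
\]
This contradicts Proposition~\ref{p:lyle}, applied to $X$ and $W$.
\end{proof}

Herzog's conjecture is the case of the next result in which $Q$ is regular, $\vf$ is surjective, and $M=R$.

\begin{theorem}\label{t:vanishing}
Let $\vf\colon Q\to R$ be a local homomorphism of finite weak category, for example one of finite flat dimension, and let $M$ be a nonzero finitely generated $R$-module. If $\aq_n(\vf;M)=0$ for $n\gg0$, or if $\aq^n(\vf;M)=0$ for $n\gg0$, then $\vf$ is complete intersection.
\end{theorem}

\begin{proof}
By Theorem~\ref{t:growth} it suffices to find a complex of finite length, with nonzero homology, on which $\gamma_\vf$ vanishes. Let $K^R$ be the Koszul complex on a generating set of $\fm_R$. The complex $W=M\otimes_RK^R$ has finite length and nonzero homology. If $L_\vf\lotimes_RM$ has bounded homology then so does $L_\vf\lotimes_RW$, and $\gamma_\vf(W)=0$.

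For cohomology, let $I$ be the injective hull of $k$ and set $W'=\Hom_R(W,I)$. This too has finite length and nonzero homology, and Matlis duality gives
\[
\Hom_R(L_\vf\lotimes_RW',I)\simeq\RHom_R(L_\vf,W)\simeq\RHom_R(L_\vf,M)\otimes_RK^R\,.
\]
If $\aq^n(\vf;M)=0$ for $n\gg0$ then the right-hand side has bounded homology, and so $\gamma_\vf(W')=0$.
\end{proof}

\begin{corollary}\label{c:schemes}
Let $f\colon X\to Y$ be a morphism of finite type between noetherian schemes that is locally of finite flat dimension; for example, $f$ is flat or $Y$ is regular. Then $f$ is a local complete intersection morphism if and only if $L_{X/Y}$ has only finitely many nonzero homology sheaves.
\end{corollary}

\begin{proof}
For a local complete intersection morphism, $L_{X/Y}$ has homology only in degrees $0$ and $1$ \cite{Qui70}. Conversely, the cotangent complex commutes with localization, so Theorem~\ref{t:vanishing} applies to each map $\mathcal O_{Y,f(x)}\to\mathcal O_{X,x}$ with $M=\mathcal O_{X,x}$. For maps essentially of finite type the definition in \ref{c:cohen} agrees with the classical one \cite[Section~5]{Avr99}.
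\end{proof}

The freedom to choose coefficients also gives information about maps of infinite flat dimension. For $M=k$ the following result is due to Avramov and Iyengar \cite{AI03}.

\begin{corollary}\label{c:retracts}
Let $R\xrightarrow{\sigma}Q\xrightarrow{\vf}R$ be local homomorphisms with $\vf\sigma=\operatorname{id}_R$. If $\aq_n(\vf;M)=0$ for $n\gg0$ and some nonzero finitely generated $R$-module $M$, then $\sigma$ is complete intersection.
\end{corollary}

\begin{proof}
The map $\sigma$ is small, since it has a left inverse, and so it has finite weak category by \ref{c:cohen}. The transitivity triangle gives $\aq_n(\sigma;M)\cong\aq_{n+1}(\vf;M)$, where $M$ is a finitely generated $Q$-module through $\vf$. Now apply Theorem~\ref{t:vanishing} to $\sigma$.
\end{proof}

Our arguments control the modules $\aq_n(\vf;M)$ on average, and they say nothing about an individual degree. We leave the following open.

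\begin{question}
If $\vf$ has finite flat dimension and is not complete intersection, is $\aq_n(\vf;R)$ nonzero for all sufficiently large $n$?
\end{question}

\section{Examples from Koszul homomorphisms}\label{s:examples}

We close by returning to the maps of Remark~\ref{r:koszul}. Let $\vf\colon Q\to R$ be a surjective Koszul homomorphism of finite projective dimension that is not complete intersection, and set $T=\Tor^Q(R,k)$. A power series with non-negative coefficients is singular at its radius of convergence, so $\rho$ is the smallest positive root of the polynomial
\[
g(t)=\sum_{i,w}(-1)^w\rank_k(T_{i,(w)})\,t^{i+w}\,.
\]
By Theorem~\ref{t:growth} we have $\gamma_\vf(M)\geqslant\rho^{-1}$ for every nonzero module $M$ of finite length. Equality holds if $k$ has characteristic zero, since then $\aq^\vf_k(t)=y(t)$. The maps in the examples below are shown to be Koszul, in any characteristic, in \cite[Section~3]{BCLP25}.

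\begin{example}[Golod homomorphisms]
If $\vf$ is Golod then $T_{>0}$ has weight one, and $g(t)=1-\sum_{i\geqslant1}\rank_k(T_i)\,t^{i+1}$. For an instance in mixed characteristic, take
\[
Q=\mathbb Z_p[\![x]\!]\quad\text{and}\quad R=Q/(p,x)^2\,.
\]
Here $g(t)=1-3t^2-2t^3=(1+t)^2(1-2t)$, and therefore
\[
\limsup_{n\to\infty}\big(\len\hh_n(L_\vf)\big)^{1/n}\geqslant2\,.
\]
\end{example}

\begin{example}[Gorenstein homomorphisms of projective dimension $3$]
Let $\vf$ be Gorenstein of projective dimension $3$, with kernel minimally generated by $r\geqslant5$ elements. Then $T_1$ and $T_2$ have rank $r$ and weight one, while $T_3$ has rank one and weight two. Thus $g(t)=1-rt^2-rt^3+t^5$. For $r=5$ this factors as $(1+t)^3(1-3t+t^2)$, and so $\gamma_\vf(M)\geqslant(3+\sqrt5)/2$ for every nonzero $R$-module $M$ of finite length.
\end{example}

\begin{thebibliography}{BCLP25}

\bibitem[AFH94]{AFH94}
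Luchezar~L. Avramov, Hans-Bj{\o}rn Foxby, and Bernd Herzog, \emph{Structure of local homomorphisms}, J. Algebra \textbf{164} (1994), no.~1, 124--145.

\bibitem[AI03]{AI03}
Luchezar~L. Avramov and Srikanth Iyengar, \emph{Andr\'e--Quillen homology of algebra retracts}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{36} (2003), no.~3, 431--462.

\bibitem[And77]{And77}
Michel Andr\'e, \emph{La $(2p+1)$-\`eme d\'eviation d'un anneau local}, Enseign. Math. (2) \textbf{23} (1977), 239--248.

\bibitem[Avr84]{Avr84}
Luchezar~L. Avramov, \emph{Local algebra and rational homotopy}, Homotopie alg\'ebrique et alg\`ebre locale, Ast\'erisque \textbf{113--114} (1984), 15--43.

\bibitem[Avr98]{Avr98}
Luchezar~L. Avramov, \emph{Infinite free resolutions}, Six lectures on commutative algebra, Progr. Math., vol. 166, Birkh\"auser, Basel, 1998, pp.~1--118.

\bibitem[Avr99]{Avr99}
Luchezar~L. Avramov, \emph{Locally complete intersection homomorphisms and a conjecture of Quillen on the vanishing of cotangent homology}, Ann. of Math. (2) \textbf{150} (1999), no.~2, 455--487.

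\bibitem[BCLP25]{BCLP25}
Benjamin Briggs, James~C. Cameron, Janina~C. Letz, and Josh Pollitz, \emph{Koszul homomorphisms and universal resolutions in local algebra}, Forum Math. Sigma \textbf{13} (2025), Paper No. e63.

\bibitem[BI23]{BI23}
Benjamin Briggs and Srikanth~B. Iyengar, \emph{Rigidity properties of the cotangent complex}, J. Amer. Math. Soc. \textbf{36} (2023), no.~1, 291--310.

\bibitem[FHT82]{FHT82}
Yves F\'elix, Stephen Halperin, and Jean-Claude Thomas, \emph{The homotopy Lie algebra for finite complexes}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{56} (1982), 179--202.

\bibitem[Fic25]{Fic25}
Antonino Ficarra, \emph{Cotangent functors and Herzog's last theorem}, preprint, 2025, arXiv:2501.13867.

\bibitem[Goe90]{Goe90}
Paul~G. Goerss, \emph{On the Andr\'e--Quillen cohomology of commutative $\mathbb F_2$-algebras}, Ast\'erisque \textbf{186} (1990).

\bibitem[Her81]{Her81}
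J\"urgen Herzog, \emph{Homological properties of the module of differentials}, notes of lectures given in Recife in 1980; reissued with an appendix by Benjamin Briggs and Srikanth~B. Iyengar, arXiv:2502.14159.

\bibitem[Lyl26]{Lyl26}
Justin Lyle, \emph{Exponential growth of Bass numbers over local rings}, preprint, 2026, arXiv:2612.28548.

\bibitem[MM65]{MM65}
John~W. Milnor and John~C. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. (2) \textbf{81} (1965), 211--264.

\bibitem[Pat76]{Pat76}
Samuel~J. Patterson, \emph{The limit set of a Fuchsian group}, Acta Math. \textbf{136} (1976), 241--273.

\bibitem[Qui67]{Qui67}
Daniel Quillen, \emph{Homotopical algebra}, Lecture Notes in Math., vol.~43, Springer, Berlin, 1967.

\bibitem[Qui70]{Qui70}
Daniel Quillen, \emph{On the (co-)homology of commutative rings}, Applications of categorical algebra, Proc. Sympos. Pure Math., vol.~17, Amer. Math. Soc., Providence, RI, 1970, pp.~65--87.

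\bibitem[Sch01]{Sch01}
Stefan Schwede, \emph{Stable homotopy of algebraic theories}, Topology \textbf{40} (2001), no.~1, 1--41.

\bibitem[Sch26]{Sch26}
Timo Sch\"urg, \emph{Quillen's finiteness conjecture for the cotangent complex in positive characteristic}, preprint, 2026, arXiv:2610.03208.

\bibitem[Tur00]{Tur00}
James~M. Turner, \emph{On simplicial commutative algebras with vanishing Andr\'e--Quillen homology}, Invent. Math. \textbf{142} (2000), no.~3, 547--558.

\bibitem[TV08]{TV08}
Bertrand To\"en and Gabriele Vezzosi, \emph{Homotopical algebraic geometry. II. Geometric stacks and applications}, Mem. Amer. Math. Soc. \textbf{193} (2008), no.~902.

\bibitem[Ulr87]{Ulr87}
Bernd Ulrich, \emph{Vanishing of cotangent functors}, Math. Z. \textbf{196} (1987), 463--484.

\end{thebibliography}

\end{document}
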